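\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Sha}{\mathrm{III}}
\DeclareMathOperator{\inv}{inv}
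\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}

\title{Reciprocity Laws and Non-periodic Statistics\\ of the First Galois Cohomology Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an asymptotic formula for the number of coclasses $f\in H^1(K,T)$ of bounded discriminant-like invariant that satisfy an arbitrary Frobenian family of local conditions. This removes the periodicity hypothesis from a theorem of Alberts and O'Dorney, for every number field $K$ and every finite Galois module $T$. The leading constant is a sum of Euler products indexed by quadratic reciprocity laws, and the power of the logarithm can exceed the Malle--Bhargava prediction. As an application, we prove the strong form of Malle's conjecture over $\Q$ for every transitive group of nilpotency class two.
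\end{abstract}

\section{Introduction}

Fix a number field $K$ and a finite Galois module $T$ over $K$. An \textbf{admissible ordering} attaches to $f\in H^1(K,T)$ an ideal $\inv(f)=\prod_pp^{\nu_p(f)}$, where the function $\nu_p:H^1(K_p,T)\to\Z_{\ge0}$ vanishes, for almost all $p$, exactly on $H^1_{ur}(K_p,T)$. Given a family $\cL=(L_v)$ of subsets $L_v\subseteq H^1(K_v,T)$, let $H^1_\cL(K,T)$ be the set of global coclasses lying in every $L_v$. We study the growth of
\[
H^1_\cL(K,T;X)=\{f\in H^1_\cL(K,T):|\inv(f)|<X\},
\]
where $|\fa|$ is the absolute norm of $\fa$. Extending \cite{Alb}, Alberts and O'Dorney proved the following. (The word Frobenian is defined below.)

\begin{theorem*}[{\cite[Theorem 1.1]{AO}}]
Assume that
\begin{enumerate}[(a)]
\item $\cL$ and $\inv$ are Frobenian;
\item for almost all $p$, the set $L_p$ contains $0$ and is stable under translation by $H^1_{ur}(K_p,T)$;
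\item $H^1_\cL(K,T)$ is nonempty.
\end{enumerate}
Then $|H^1_\cL(K,T;X)|\sim cX^{1/a}(\log X)^{b-1}$, where $c>0$ and $a,b$ are given by the Malle--Bhargava principle.
\end{theorem*}

Hypothesis (b), which we call \textbf{periodicity}, says that the local conditions see inertia but not Frobenius. It makes the dual side of Poisson summation a finite sum, as in the work of Frei--Loughran--Newton \cite{FLN}. The later results of Darda--Yasuda on heights of torsors \cite{DY}, of Alberts on power savings \cite{Alb2}, and of Tavernier on restricted ramification \cite{Tav} also concern the periodic case. Many natural conditions, such as the solvability of an embedding problem, are not periodic. The last section of \cite{AO} raises the non-periodic problem and leaves it open already for $K=\Q$ and $T=C_2$. We solve it under hypothesis (a) alone.

Put $n=|T|$. Let $F/K$ be a finite Galois extension over which $T$ and $\mu_n$ have trivial action, let $G=\Gal(F/K)$, and let $\kappa:G\to(\Z/n\Z)^\times$ be the cyclotomic character. A cocycle $f$ defines a homomorphism $\rho_f:G_K\to T\rtimes G$ by $s\mapsto(f(s),s|_F)$. A \textbf{tame pair} is a pair $(x,\delta)$ with $x\in T$, $\delta\in T\rtimes G$ and $\delta x\delta^{-1}=\kappa(\delta)x$. We combine $\cL$ and $\inv$ by setting $e_v(f)=\nu_v(f)$ for $f\in L_v$ and $e_v(f)=\infty$ otherwise, with $\nu_v=0$ at infinite places.

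\begin{definition}
We call $\cL$ and $\inv$ \textbf{Frobenian} if there are a field $F$ as above, a finite set $S$ of places containing those that divide $n\infty$ or ramify in $F$, and a conjugation-invariant function $e$ on tame pairs, with the following property. For every $p\notin S$ one can choose an embedding $\bar K\to\bar K_p$, a generator $\tau_p$ of tame inertia and a Frobenius lift $\phi_p$ such that
\[
e_p(f)=e(f(\tau_p),\rho_f(\phi_p))\qquad\text{for all }f\in Z^1(K_p,T).
\]
\end{definition}

The choices may vary with $p$ in any way. The \textbf{type} of a coclass $f$ is the subgroup $\Delta=\rho_f(G_K)$, taken up to conjugation by $T$. We call $\Delta$ \textbf{viable} if it is the type of some element of $H^1_\cL(K,T)$. Let $a(\Delta)$ be the least value of $e(x,\delta)$ on tame pairs with $x,\delta\in\Delta$ and $x\ne0$, or $\infty$ if there are none. Call the pairs attaining this value \textbf{minimal}, and put
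\[
b(\Delta)=\frac{\#\{\text{minimal pairs}\}}{|\Delta|}.
\]

\begin{theorem}\label{thm:main}
Let $T$ be a finite Galois module over a number field $K$, and let $\cL$ and $\inv$ be Frobenian. If $\Delta$ is viable and $a(\Delta)<\infty$, then
\[
\#\{f\in H^1_\cL(K,T;X)\text{ of type }\Delta\}\sim c(\Delta)X^{1/a(\Delta)}(\log X)^{b(\Delta)-1}
\]
for an explicit constant $c(\Delta)>0$. Consequently, either $H^1_\cL(K,T)$ is finite or
\[
|H^1_\cL(K,T;X)|\sim cX^{1/a}(\log X)^{b-1}
\]
with $c>0$. Here $a$ is the least $a(\Delta)$ among viable types, and $b$ is the greatest $b(\Delta)$ among viable types with $a(\Delta)=a$.
\end{theorem}

We do not even require $L_p$ to contain the unramified coclasses. Two things happen here that do not happen in the periodic case. The Malle--Bhargava principle, as formulated in \cite[Section 3]{AO}, predicts the exponent $b(T\rtimes G)$, but a smaller type can have a larger exponent (Example \ref{ex:thin}). Also, the constant $c(\Delta)$, given in Theorem \ref{thm:constant}, involves quadratic functions on adelic cohomology as well as characters. These create new obstructions to viability (Example \ref{ex:obstruction}).

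Theorem \ref{thm:main} also counts nonabelian extensions with no subfield held fixed. For a transitive group $\cG\subseteq S_d$, let $\ind(y)$ be $d$ minus the number of cycles of $y$. Let $a(\cG)$ be the least index of a nonidentity element, and let $b(\Q,\cG)$ be the number of classes of elements of that index under conjugation and invertible powers.

\begin{corollary}\label{cor:nilpotent}
Let $\cG\ne1$ be a finite group whose commutator subgroup is central.
\begin{enumerate}[(i)]
\item If $\cG\subseteq S_d$ is transitive, then the number of degree $d$ number fields with Galois group $\cG$ and absolute discriminant less than $X$ is asymptotic to $cX^{1/a(\cG)}(\log X)^{b(\Q,\cG)-1}$ for some $c>0$.
\item Let $\Theta\subseteq\cG\times(\Z/|\cG|\Z)^\times$ be the image of $(\psi,\kappa)$ for some surjection $\psi:G_\Q\to\cG$, and suppose $\Theta\cap\cG\ne1$. The number of such $\psi$ whose product of ramified primes is less than $X$ is asymptotic to $cX(\log X)^{b-1}$ for some $c>0$. Here $b$ is the number of orbits of $\Theta$ on $(\Theta\cap\cG)\setminus\{1\}$ under $(u,k).y=uy^{1/k}u^{-1}$.
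\end{enumerate}
\end{corollary}

Part (i) is the strong form of Malle's conjecture \cite{Mal} for these groups. Nonabelian cases known before include $D_4$ in degree $4$ \cite{CDO} and degree $8$ \cite{SV}, the Heisenberg group in degree $9$ \cite{FKo}, and groups whose elements of minimal index are central \cite{KP1}. Further nilpotent cases, some conditional, are in \cite{AB}. Part (ii) is the class two case of the asymptotic conjectured by Koymans--Pagano \cite[Section 1.3]{KP2}, with the cyclotomic action normalized as above, whenever there are fields to count. In Example \ref{ex:Heis} we also obtain the leading constant conjectured by Miller--Santens \cite{MS} for the Heisenberg group over $\mathbb F_4$.

The proof expands the local conditions into characters of the Frobenius coordinate and discards terms containing two ``linked'' primes. This is the method of Heath-Brown \cite{HB} and Fouvry--Kl\"uners \cite{FK}, developed for Selmer groups of Galois modules by Smith \cite{Smi}. For families of conics, Chan--Koymans--Rome \cite{CKR} matched the surviving terms with Brauer classes. In our setting they are characters of the second degree in the sense of Weil \cite{Weil}; quadratic forms on adelic cohomology also appear in \cite{PR}. The shape of our constant follows the conjecture of Loughran--Santens \cite{LS}, and the separation into types follows \cite{Tur,KP2}. We obtain no error term, and we prove Corollary \ref{cor:nilpotent} only over $\Q$.

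Throughout, $C$ and $\eta$ denote large and small positive constants that may change from line to line. They and all implied constants depend only on $K,T,F,S,\cL,\inv$ unless we say otherwise. We write $\omega(\fa)$ for the number of primes dividing $\fa$.

\section{Reciprocity laws on adelic cohomology}

Let $N$ be a finite $G$-module killed by $n$, and let $N^*=\Hom(N,\mu_n)$. The \textbf{adelic cohomology} $H^1(\A_K,N)$ is the restricted product of the groups $H^1(K_v,N)$ with respect to their unramified subgroups. Each point of $H^1(K_v,N)$ is given measure $1/|H^0(K_v,N)|$, so that $H^1_{ur}(K_p,N)$ has measure $1$. We write $\langle\,,\rangle=\prod_v\langle\,,\rangle_v$ for the Tate pairing, with values in $\C^\times$.

By Poitou--Tate duality \cite[Theorem 8.6.10]{NSW}, the images of $H^1(K,N)$ and $H^1(K,N^*)$ in adelic cohomology are discrete and are each other's annihilators. The kernel $\Sha^1(K,N)$ of localization is finite. For a locally constant function $\Phi$ of compact support, the Poisson formula of \cite[Section 2]{AO} reads
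\begin{equation}\label{eq:Poisson}
\sum_{h\in H^1(K,N)}\Phi(h)=\frac{|H^0(K,N)|}{|H^0(K,N^*)|}\sum_{g\in H^1(K,N^*)}\int_{H^1(\A_K,N)}\Phi(h)\langle h,g\rangle\,dh.
\end{equation}

\subsection{Residues}

Fix a generator $\zeta$ of $\mu_n$. For $p\notin S$, let $t_p$ be a power of $\tau_p$ that multiplies the $n$th roots of a uniformizer by $\zeta$. The \textbf{residue} of a cocycle $h$ at $p$ is $x_p(h)=h(t_p)$, a unit multiple of $h(\tau_p)$. Let $\sigma_p\in G$ be the image of $\phi_p$, and put $N^{[\sigma]}=\{x\in N:\sigma x=\kappa(\sigma)x\}$. The presentation of the tame Galois group gives
\begin{equation}\label{eq:coords}
Z^1(K_p,N)\cong N^{[\sigma_p]}\times N,\qquad h\mapsto(x_p(h),h(\phi_p)),
\end{equation}
and the coboundaries correspond to $0\times(\sigma_p-1)N$. In particular our measure gives mass $1/|N|$ to each cocycle.

For $x\in N$ and $\xi\in N^*$, let $[x,\xi]$ be the image of $\xi(x)$ under $\zeta\mapsto\exp(2\pi i/n)$. Then $[sx,s\xi]=[x,\xi]^{\kappa(s)}$. Hence $(N^*)^{[\sigma]}$ is the group of $\sigma$-invariant characters of $N$, and likewise with $N$ and $N^*$ exchanged. With a suitable global choice of sign for the Tate pairing,
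\begin{equation}\label{eq:Tate}
\langle h,g\rangle_p=\begin{cases}[h(\phi_p),x_p(g)]&\text{if $h$ is unramified,}\\ {[x_p(h),g(\phi_p)]^{-1}}&\text{if $g$ is unramified.}\end{cases}
\end{equation}
Indeed, $x_p(g)$ defines a $G_{K_p}$-map $N\to\Z/n\Z$, and functoriality reduces the first case to the pairing of an unramified character with a uniformizer. The second case follows because the cup product is skew-symmetric in degree one.

\begin{lemma}\label{lem:residues}
If $S$ is large enough, the residue map $H^1(K,N)\to\bigoplus_{p\notin S}N^{[\sigma_p]}$ is surjective with finite kernel.
\end{lemma}

\begin{proof}
The kernel is finite by Hermite's theorem. By duality, the cokernel is dual to the adelic image of the group of $g\in H^1(K,N^*)$ that are unramified outside $S$ and trivial on $S$. This image is finite. For each nonzero element of it, add to $S$ a place where that element is nonzero.
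\end{proof}

We enlarge $S$ so that the lemma holds for all submodules of $T$ and their duals. The letters $\fm,\fn,\fq$ will denote squarefree ideals prime to $S$. For a fixed module of order at most $n$, there are $O(n^{\omega(\fn)})$ global cocycles unramified outside $S$ and $\fn$.

\subsection{Quadratic reciprocity laws}

For a submodule $M\subseteq T$, let $\cA$ be the finite group of $G$-maps $A:M\to M^*$ such that $[x,Ay][y,Ax]=1$ for all $x,y\in M$. Since both $A$ and the cup product are skew-symmetric, the form $\langle h,Ah'\rangle_v$ on $H^1(K_v,M)$ is symmetric.

\begin{definition}
A \textbf{reciprocity law} for $M$ with \textbf{polarization} $A\in\cA$ is a family of functions $\gamma_v:H^1(K_v,M)\to\C^\times$ such that
\begin{enumerate}[(a)]
\item $\gamma_v(h+h')=\gamma_v(h)\gamma_v(h')\langle h,Ah'\rangle_v$;
\item $\gamma_p=1$ on $H^1_{ur}(K_p,M)$ for almost all $p$;
\item $\gamma(h):=\prod_v\gamma_v(h_v)$ equals $1$ for all $h\in H^1(K,M)$.
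\end{enumerate}
\end{definition}

The laws form a group. By \eqref{eq:Tate} at a prime split in $F$, a law determines its polarization. From (a) we get $\gamma_v(kh)=\gamma_v(h)^k\langle h,Ah\rangle_v^{k(k-1)/2}$, so $\gamma_v^{2n}=1$. By duality, the laws with polarization $0$ are the characters $\langle\cdot,g\rangle$ with $g\in H^1(K,M^*)$.

\begin{lemma}\label{lem:laws}
Every $A\in\cA$ is the polarization of a law $\gamma_A$.
\end{lemma}

\begin{proof}
The symmetric $2$-cocycle $\langle h,Ah'\rangle_v$ defines an abelian extension of $H^1(K_v,M)$ by $\C^\times$. It splits, which gives $\gamma_v$ satisfying (a). For $p\notin S$ the restriction of $\gamma_p$ to the unramified subgroup is a character. Dividing by an extension of that character, we obtain (b). The form $\langle h,Ah'\rangle$ is trivial on global coclasses, so $\gamma$ restricts to a character of their discrete image. Extend this to a continuous character of $H^1(\A_K,M)$ and divide by it to obtain (c).
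\end{proof}

We fix such laws $\gamma_A$ and enlarge $S$ a last time, so that they satisfy (b) at all $p\notin S$. Every law equals $\gamma_A\langle\cdot,g\rangle$ for exactly $|\Sha^1(K,M^*)|$ pairs $(A,g)$.

\subsection{The leading constant and viability}\label{sec:constant}

Fix a subgroup $\Delta\subseteq T\rtimes G$ surjecting onto $G$, and assume
\begin{equation}\label{eq:standing}
a:=a(\Delta)<\infty,\qquad e(0,\delta)=0\text{ for all }\delta\in\Delta.
\end{equation}
Put $b=b(\Delta)>0$. The first entries of the minimal pairs generate a subgroup $M\subseteq\Delta\cap T$. It is a submodule, because the set of minimal pairs is stable under conjugation by $\Delta$.

Let $N\subseteq M$ be a submodule. A \textbf{base} for $N$ is a surjection $\pi:G_K\to\Delta/N$ of the form $\rho_f\bmod N$, where $\rho_f(G_K)\subseteq\Delta$. Its \textbf{conductor} $\fm$ is the product of the primes outside $S$ at which it ramifies. Two bases differ by a cocycle valued in $T/N$, so there are $O(n^{\omega(\fm)})$ bases of conductor $\fm$. By Lemma \ref{lem:residues} we can choose $f=f_\pi$ unramified outside $S$ and $\fm$. For $p\notin S$ not dividing $\fm$, put
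\[
\Omega_p=\{h\in H^1(K_p,N):e_p(f_\pi+h)=a\}.
\]
By \eqref{eq:coords}, the cocycles representing elements of $\Omega_p$ correspond to the minimal pairs $(x,\delta)$ with $x\in N$ and $\delta N=\pi(\phi_p)$. Thus the measure of $\Omega_p$ is a class function of $\pi(\phi_p)$. When $N=M$, its mean is $b$.

Now let $\pi$ be a base for $M$. Define $\cB_\pi$ to be the group of laws $\gamma$ for which
\[
\sum_{p\,:\,\gamma_p\text{ is not identically $1$ on }\Omega_p}\frac1{|p|}<\infty.
\]
For $\gamma\in\cB_\pi$ put
\[
c_\pi(\gamma)=\lim_{s\to1^+}(s-1)^b\prod_v\int_{H^1(K_v,M)}\gamma_v(h)\,|v|^{-se_v(f_\pi+h)/a}\,dh.
\]
Here and below we put $|v|=2$ at infinite places, so that $|v|^0=1$ and $|v|^{-\infty}=0$ for every $v$.

\begin{theorem}\label{thm:constant}
Assume \eqref{eq:standing}, and let $T_\Delta$ be the normalizer of $\Delta$ in $T$. The groups $\cB_\pi$ are finite, and the number of $f\in H^1_\cL(K,T;X)$ of type $\Delta$ is $(c(\Delta)+o(1))X^{1/a}(\log X)^{b-1}$, where
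\[
c(\Delta)=\frac{|M|\,|\Sha^1(K,M^*)|}{[T_\Delta:T^G]\,|H^0(K,M^*)|}\cdot\frac{a^{1-b}}{\Gamma(b)}\sum_\pi\sum_{\gamma\in\cB_\pi}c_\pi(\gamma).
\]
The outer sum runs over the bases for $M$ and converges. The inner sum is nonnegative. It is positive if and only if there is an $h\in H^1(\A_K,M)$ with $f_\pi+h_v\in L_v$ for all $v$ and $\gamma(h)=1$ for all $\gamma\in\cB_\pi$.
\end{theorem}

We prove this in Section \ref{sec:proof}. It implies Theorem \ref{thm:main}, as follows. If $a(\Delta)=\infty$, the elements of $H^1_\cL(K,T)$ of type $\Delta$ are unramified outside $S$, so they are finite in number. Otherwise, let $f\in H^1_\cL(K,T)$ have type $\Delta$. The Chebotarev density theorem for $\rho_f$ gives \eqref{eq:standing}. The inner sum is positive for $\pi=\rho_f\bmod M$, because the global coclass $h=f-f_\pi$ satisfies every law.

It also gives a non-periodic version of the viability criterion of \cite{AO}.

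\begin{corollary}\label{cor:viable}
Let $\cL$ be Frobenian, with $H^1_{ur}(K_p,T)\subseteq L_p$ for almost all $p$. Suppose that $T$ is generated by the elements $x$ with $e(x,\delta)<\infty$ for some $\delta$. Then there is a finite group $\cB$ of laws for $T$ such that the following are equivalent: $H^1_\cL(K,T)$ is nonempty; some adelic coclass in $\prod_vL_v$ satisfies every law in $\cB$; the type $T\rtimes G$ is viable.
\end{corollary}

\begin{proof}
Order by the product of ramified primes and take $\Delta=T\rtimes G$. Then $M=T$, there is a single base $\pi$, and we may take $f_\pi=0$ and $\cB=\cB_\pi$.
\end{proof}

\section{Sums over primes}

\subsection{Frobenian and multiplicative functions}

We need the Chebotarev density theorem in varying fields. The function $\lambda$ below records the cost, including that of exceptional zeros.

\begin{lemma}\label{lem:Cheb}
There is a function $\lambda(\fm)\ge\log(9|\fm|)$ with the following properties.
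\begin{enumerate}[(a)]
\item $\lambda(\fm)\ll_\epsilon|\fm|^\epsilon$ for every $\epsilon>0$.
\item For fixed $k$ and all $z\geq3$, the sum of $k^{\omega(\fm)}\lambda(\fm)^k/|\fm|$ over the $\fm$ whose prime factors have norm at most $z$ is $\ll_k(\log z)^{O_k(1)}$.
\item Let $E/K$ be Galois of bounded degree and unramified outside $S$ and $\fm_1\fm_2\fm_3$. Let $r$ be a bounded class function on $\Gal(E/K)$ with mean $\bar r$, and put $\Lambda=\lambda(\fm_1)\lambda(\fm_2)\lambda(\fm_3)$. Summing over $p\notin S$ prime to $\fm_1\fm_2\fm_3$, we have
\begin{align*}
\sum_{|p|\le y}r(\phi_p)&=\bar r\operatorname{Li}(y)+O\big(y\exp(-(\log y)^{1/3})\big)&&(\log y\ge\Lambda),\\
\sum_{|p|\le y}\frac{r(\phi_p)}{|p|}&=\bar r\log\log y+O(\log\Lambda)&&(y\ge2).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d_1\le d_2\le\cdots$ be the absolute discriminants of the quadratic fields whose zeta function has a largest real zero $\beta_j>1-\eta_0/\log d_j$. If $\eta_0$ is small, then $d_{j+1}>d_j^2$ by Landau's theorem, and $(1-\beta_j)^{-1}\ll_\epsilon d_j^\epsilon$ by Siegel's \cite[Chapters 14 and 21]{Dav}. Put
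\[
\lambda(\fm)=(\log 9|\fm|)^3+\max\{(1-\beta_j)^{-2}:\gcd(d_j,|\fm|)\ge d_j^{1/4}\},
\]
where an empty maximum is $0$. Only $d_j\le|\fm|^4$ occur, which gives (a).

For (b), use $(\log9|\fm|)^{3k}\ll(\log z)^{3k}|\fm|^{1/\log z}$ on the first term. The $k$th power of the second term is $\ll\sum_jd_j^{1/10-1/4}\gcd(d_j,|\fm|)$. Moreover
\[
\sum_\fm\frac{k^{\omega(\fm)}\gcd(d_j,|\fm|)}{|\fm|}\le\prod_{|p|\le z}\Big(1+\frac{k\gcd(d_j,|p|)}{|p|}\Big)\ll d_j^{1/10}(\log z)^k,
\]
and $\sum_jd_j^{-1/20}$ converges.

For (c), the absolute discriminant of $E$ satisfies $\log d_E\ll\Lambda^{1/3}$. Once $\log y\ge C(\log d_E)^2$, the theorem of Lagarias--Odlyzko \cite{LO} gives the first formula with error $O(y^\beta+y\exp(-\eta\sqrt{\log y}))$, where $\beta$ is the possible exceptional zero of $\zeta_E$. By Stark \cite[Lemma 8]{Sta}, either $1-\beta\gg1/\log d_E$ or $\beta$ is a zero of the zeta function of a quadratic subfield of $E$. So it remains to consider $\beta\le\beta_j$, where $d_j$ divides a fixed multiple of $|\fm_1\fm_2\fm_3|$. Unless $d_j$ is bounded, $\gcd(d_j,|\fm_i|)\ge d_j^{1/4}$ for some $i$. In all cases $1-\beta\gg\Lambda^{-1/2}$, which proves the first formula. The second follows by partial summation, with a trivial bound for $\log|p|\le\Lambda$.
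\end{proof}

For a bounded complex function $r$ on the primes of $K$, write
\[
J_r(s)=\exp\Big(\sum_pr(p)|p|^{-s}\Big)=\sum_{m\ge1}\alpha_r(m)m^{-s},\qquad \Sigma_r(Y)=\sum_{m<Y}\alpha_r(m).
\]
The function $\alpha_r$ is multiplicative, and the coefficients of $J_r'/J_r$ are bounded by a constant multiple of the von Mangoldt function. Therefore Shiu's bound \cite{Shiu} and Hal\'asz's theorem, in the form \cite[Theorem 1.1]{GHS}, give
\begin{align}
\sum_{m<Y}|\alpha_r(m)|&\ll\frac Y{\log2Y}\exp\Big(\sum_{|p|\le Y}\frac{|r(p)|}{|p|}\Big)&&(Y\ge1),\label{eq:Shiu}\\
\Sigma_r(Y)&\ll\frac Y{\log Y}\Big(\int_{1/\log Y}^1\sup_{t\in\mathbb R}\frac{|J_r(1+u+it)|}{1+|t|}\frac{du}u+(\log\log Y)^C\Big)&&(Y\text{ large}).\label{eq:Halasz}
\end{align}
We will also use the elementary inequality
\begin{equation}\label{eq:logs}
\log2X\ll\log(2d)\log(2X/d)\qquad(1\le d\le X).
\end{equation}

\subsection{Linked primes}

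Let $N\subseteq T$ be a submodule. A \textbf{marked prime} is a triple $P=(p,x_P,\xi_P)$ with $p\notin S$, $x_P\in N^{[\sigma_p]}$ and $\xi_P\in(N^*)^{[\sigma_p]}$. By Lemma \ref{lem:residues}, choose $h_P\in Z^1(K,N)$ and $g_P\in Z^1(K,N^*)$ that are unramified outside $S\cup\{p\}$ and have residues $x_P$ and $\xi_P$ at $p$. The \textbf{color} of $P$ consists of $\sigma_p$, $x_P$, $\xi_P$ and the local coclasses of $h_P$ and $g_P$ on $S$. There are finitely many colors.

For marked primes $P,Q$ above distinct primes $p,q$, put
\[
B(P,Q)=[h_Q(\phi_p),\xi_P]\,[h_P(\phi_q),\xi_Q].
\]
We call $P$ and $Q$ \textbf{linked} if $[sx_Q,\xi_P][x_P,s\xi_Q]\ne1$ for some $s\in G$. This relation is symmetric and depends only on the colors.

\begin{lemma}\label{lem:bilinear}
Let $P$ and $Q$ run over the marked primes of two linked colors, which may coincide. For $|\alpha_P|,|\beta_Q|\le1$ and $Y,z\ge2$,
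\[
\sum_{\substack{p\ne q,\ |p|,|q|>z\\|p||q|<Y}}\alpha_P\beta_QB(P,Q)\ll Yz^{-\eta}\log Y.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Tate}, the identity $\langle h_P,g_Q\rangle=1$ says that
\[
[h_P(\phi_q),\xi_Q]=[x_P,g_Q(\phi_p)]\prod_{v\in S}\langle h_P,g_Q\rangle_v^{-1}.
\]
So, up to a factor determined by the colors, $B(P,Q)=\psi_Q(\phi_p)$, where
\[
\psi_Q(s)=[h_Q(s),\xi_P]\,[x_P,g_Q(s)].
\]
Let $E\subseteq F$ be the fixed field of $\sigma_p$. Both $E$ and $\psi_Q$ depend on $P$ only through its color. As $[\cdot,\xi_P]$ and $[x_P,\cdot]$ are $\sigma_p$-invariant, $\psi_Q$ is a character of $G_E$. It has order dividing $n$ and is unramified outside $S$ and $q$. It is ramified at some prime above $q$, since $\psi_Q(st_qs^{-1})=[sx_Q,\xi_P][x_P,s\xi_Q]$ for $s\in G_K$.

View $\psi_Q$ as a ray class character of $E$ modulo $q$ times a fixed modulus supported on $S$. Then $\psi_Q(\phi_p)=\psi_Q(\mathfrak p)$ for a prime $\mathfrak p\mid p$ of norm $|p|$, and $\psi_Q(\mathfrak p)=0$ if $p=q$. For $Q\ne Q'$ the character $\psi_Q\overline{\psi_{Q'}}$ is nonprincipal. By Landau's form of the P\'olya--Vinogradov inequality \cite{Lan}, its sum over the ideals of norm at most $y$ is $\ll|qq'|^Cy^{1-\eta}$.

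Let $\Sigma$ be the sum over a box $|p|\le Y_1$, $|q|\le Y_2$. By symmetry assume $Y_2\le Y_1$. We lengthen the sum over $\mathfrak p$ by H\"older's inequality, as in \cite{FIMR}, and then bound the norm of a Gram matrix by its largest row sum. For a large fixed integer $k$ and some coefficients $|\alpha'_\fa|\le k!$, this gives
\begin{align*}
|\Sigma|^{2k}&\ll Y_2^{2k-1}\sum_Q\Big|\sum_{|\fa|\le Y_1^k}\alpha'_\fa\psi_Q(\fa)\Big|^2
\ll Y_2^{2k-1}Y_1^k\max_Q\sum_{Q'}\Big|\sum_{|\fa|\le Y_1^k}\psi_Q\overline{\psi_{Q'}}(\fa)\Big|\\
&\ll Y_2^{2k-1}Y_1^k\big(Y_1^k+Y_2^CY_1^{k(1-\eta)}\big)\ll Y_2^{2k-1}Y_1^{2k}.
\end{align*}
Thus $\Sigma\ll Y_1Y_2\min(Y_1,Y_2)^{-1/2k}$.

Finally, we may assume $Y>z^2$. Put $\theta=z^{-1/4k}$, and cut the range of $|p|$ into $O(\theta^{-1}\log Y)$ intervals $(y,(1+\theta)y]$. On each, replace $|p||q|<Y$ by $(1+\theta)y|q|<Y$. Each resulting box contributes $O(Y\theta^2)$. The lost pairs have $Y/(1+\theta)\le|p||q|<Y$. There are $O(\theta Y)$ of them, since an integer equals $|p||q|$ in $O(1)$ ways.
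\end{proof}

\section{Non-periodic $w$}\label{sec:proof}

We now prove Theorem \ref{thm:constant}, in the notation of Section \ref{sec:constant}. Let $\cN(X)$ count the cocycles $f$ that satisfy $\cL$ and have $\rho_f(G_K)=\Delta$ and $|\inv(f)|^{1/a}<X$. The number of coclasses in the theorem is
\begin{equation}\label{eq:rescale}
\cN(X^{1/a})/[T_\Delta:T^G].
\end{equation}
A quantity is \textbf{negligible} if it is $o(X(\log X)^{b-1})$. Since $b>0$, this includes $X/\log X$.

Put $z=(\log X)^{C_0}$ for a large constant $C_0$. A prime $p\notin S$ is \textbf{large} if $|p|>z$, and all other places are \textbf{small}. Every ramified prime outside $S$ has $e_p(f)\ge a$. So the number of $f$ counted by $\cN(X)$ with $e_p(f)>a$ at some large prime is
\[
\ll\sum_{|p|>z}\ \sum_{|\fn|<X|p|^{-1-1/a}}n^{\omega(\fn)}\ll X(\log X)^Cz^{-1/a},
\]
which is negligible. For each remaining $f$, the residues at large primes generate a submodule $N\subseteq M$, and $\rho_f\bmod N$ is a base that is unramified at all large primes. In this section, sums over $\pi$ are restricted to such bases.

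Given $N$ and $\pi$, let $w$ be the indicator function of the compact open set of $h\in H^1(\A_K,N)$ such that
\[
\prod_v|v|^{e_v(f_\pi+h)/a}<X\quad\text{and}\quad e_p(f_\pi+h)\le a\text{ for all large }p.
\]
Let $R(h)$ be the set of large primes at which $h$ ramifies. Call $h$ \textbf{spanning} if its residues at these primes generate the module $N$. If $h$ is global and spanning, then the image of $\rho_{f_\pi+h}$ contains $N$ and so equals $\Delta$. Hence, up to a negligible error,
\begin{equation}\label{eq:fibres}
\cN(X)=\sum_{N\subseteq M}\frac{|N|}{|H^0(K,N)|}\sum_\pi\sum_{\substack{h\in H^1(K,N)\\\text{spanning}}}w(h).
\end{equation}
We evaluate this in four steps.
\begin{enumerate}
\item We expand $w$ in characters at the large primes and remove the terms containing a linked pair.
\item We show that the remaining terms are indexed by $\cA$, and apply Poisson summation to each.
\item We bound the term belonging to one reciprocity law, uniformly in the law and the base.
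\item We sum over the laws and show that the main terms do not cancel.
\end{enumerate}

\subsection{Removing linked pairs}

For a large prime $p$ and $\xi\in(N^*)^{[\sigma_p]}$, put
\[
w_p^\xi(h)=\int_{H^1_{ur}(K_p,N)}\mathbf 1_{\Omega_p}(h+u)\,[u(\phi_p),\xi]\,du.
\]
Then $\sum_\xi w_p^\xi=\mathbf 1_{\Omega_p}$ and $|w_p^\xi|\le w_p^0\le1$. For unramified $u$ we have
\begin{equation}\label{eq:shift}
w_p^\xi(h+u)=[u(\phi_p),\xi]^{-1}w_p^\xi(h).
\end{equation}
Let $\Xi(h)=\prod_{p\in R(h)}(N^*)^{[\sigma_p]}$. By \eqref{eq:standing}, unramified primes outside $S$ impose no condition, so
\[
w(h)=\sum_{\xi\in\Xi(h)}w_\xi(h),\qquad w_\xi(h)=w^{\rm sm}(h)\prod_{p\in R(h)}w_p^{\xi_p}(h),
\]
where $w^{\rm sm}$ is the indicator function of the condition $\prod_{v\text{ small}}|v|^{e_v(f_\pi+h)/a}\prod_{p\in R(h)}|p|<X$. Each $\xi\in\Xi(h)$ gives marked primes $(p,x_p(h),\xi_p)$ for $p\in R(h)$. Let $\Xi_0(h)$ be the set of $\xi$ for which no two distinct ones are linked.

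\begin{proposition}\label{prop:linked}
Let $h\in H^1(K,N)$ run over the coclasses satisfying any given condition on the multiset $\{x_p(h):p\in R(h)\}$. If $C_0$ is large enough, then
\[
\sum_\pi\sum_h\sum_{\xi\in\Xi(h)\setminus\Xi_0(h)}w_\xi(h)\ll\frac X{\log X}.
\]
\end{proposition}

\begin{proof}
Let $\ell(h,\xi)\ge1$ be the number of ordered linked pairs $(P,Q)$. Count each term once for each such pair, with weight $1/\ell(h,\xi)$. Write $h=h'+h_P+h_Q$, and let $\xi'$ be the restriction of $\xi$ to $R(h')=R(h)\setminus\{p,q\}$. Let $\fn$ be the product of the primes outside $S$ at which $f_\pi+h'$ ramifies. Then $\fm\mid\fn$, and $h'$ is unramified outside $S$ and $\fn$.

Fix $\pi$, $h'$, $\xi'$, the colors of $P$ and $Q$, and the local coclasses of $h_P$ and $h_Q$ at the primes dividing $\fn$. For a given $\fn$ there are $O(C^{\omega(\fn)})$ choices. They determine $\ell(h,\xi)$, the multiset of residues, and $e_v(f_\pi+h)$ at every small place. So $w^{\rm sm}(h)=1$ becomes a condition $|p||q|<Y$, for some fixed $Y\le X/|\fn|$. Apart from this and $p\ne q$, each constraint involves only one of $P$ and $Q$. The factors of $w_\xi(h)$ at the primes of $R(h')$ are fixed. By \eqref{eq:shift}, the other two have product
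\[
w_p^{\xi_P}(h'+h_P)\,w_q^{\xi_Q}(h'+h_Q)\,\overline{B(P,Q)}.
\]
Lemma \ref{lem:bilinear} now bounds the whole sum by
\[
\sum_{|\fn|<X}C^{\omega(\fn)}\frac X{|\fn|}z^{-\eta}\log X\ll X(\log X)^Cz^{-\eta},
\]
where $C$ and $\eta$ do not depend on $C_0$.
\end{proof}

\textbf{Remark:} The coclass of $h_P$ at its own prime $p$ involves spin symbols as in \cite{FIMR}. It entered only through the arbitrary coefficients in Lemma \ref{lem:bilinear}, so we need nothing about its distribution.

\subsection{Poisson summation for the unlinked terms}

Call $h$ \textbf{rich} if the elements that occur as $x_p(h)$ for more than $n$ primes $p\in R(h)$ generate the module $M$. Otherwise call it \textbf{poor}. If $N\ne M$, every $h$ is poor.

\begin{lemma}\label{lem:unlinked}
If $h$ is spanning, then $|\Xi_0(h)|\ll1$. If $h$ is rich, then $A\mapsto Ax(h):=(Ax_p(h))_{p\in R(h)}$ is a bijection $\cA\to\Xi_0(h)$.
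\end{lemma}

\begin{proof}
Write $x_p=x_p(h)$. Choose a set $R_0\subseteq R(h)$ of at most $n$ primes whose residues generate $N$. If $\xi,\xi'\in\Xi_0(h)$ agree on $R_0$, then $[sx_q,\xi_p-\xi'_p]=1$ for all $p\notin R_0$, $q\in R_0$ and $s\in G$. So $\xi=\xi'$, which proves the first claim.

Now let $h$ be rich. The map is well defined and injective by the definitions. Take $\xi\in\Xi_0(h)$, and give $M\oplus M^*$ the perfect symmetric pairing $((x,\chi),(x',\chi'))\mapsto[x,\chi'][x',\chi]$. Let $W$ be the submodule generated by the values that $(x_p,\xi_p)$ takes at least twice. Any two such values, equal or not, are taken at two distinct primes, so $W\subseteq W^\perp$. By the pigeonhole principle $W$ surjects onto $M$. Since $|W||W^\perp|=|M|^2$, we conclude that $W=W^\perp$ and that $W$ is the graph of some $A\in\cA$. For any $p\in R(h)$, each generator of $W$ occurs at a prime other than $p$. Hence $(x_p,\xi_p)\in W^\perp=W$, that is, $\xi_p=Ax_p$.
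\end{proof}

\begin{lemma}\label{lem:poor}
For every $N\subseteq M$, the sum $\sum_\pi\sum_{h\text{ poor}}w_0(h)$ is negligible.
\end{lemma}

\begin{proof}
If $h$ is poor, there is a proper submodule $N'$ of $M$ such that $j(h)=\#\{p\in R(h):x_p(h)\notin N'\}$ is at most $n^2$. So it suffices to fix $N'$ and bound $\sum_\pi\sum_h2^{-j(h)}w_0(h)$.

The factor $w_p^0(h)$ depends only on $x_p(h)$. Let $r'(p)$ be its sum over all residues, where those outside $N'$ have weight $1/2$. This is the correspondingly weighted measure of $\Omega_p$. It is a class function of $\pi(\phi_p)$, and its mean $b'$ does not depend on $\pi$. Some minimal pair has its first entry outside $N'$, so $b'<b$.

Let $\fn$ be the product of the small primes outside $S$ and $\fm$ at which $h$ ramifies. The residues determine $h$ up to $O(1)$ choices. By \eqref{eq:Shiu}, \eqref{eq:logs} and Lemma \ref{lem:Cheb}(c), our sum is
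\[
\ll\sum_\pi\sum_\fn n^{\omega(\fm\fn)}\Sigma_{r'}\Big(\frac X{|\fm\fn|}\Big)\ll X(\log X)^{b'-1}\sum_{\fm,\fn}\frac{C^{\omega(\fm\fn)}\lambda(\fm)^C\lambda(\fn)}{|\fm\fn|}.
\]
The last sum is $\ll(\log\log X)^C$ by Lemma \ref{lem:Cheb}(b).
\end{proof}

Apply Proposition \ref{prop:linked} to \eqref{eq:fibres}. As $|w_\xi|\le w_0$, the two lemmas let us discard the poor spanning coclasses, replace $\Xi_0(h)$ by $\cA$ for the rich ones, and then restore all poor coclasses for $N=M$. Up to a negligible error,
\[
\cN(X)=\frac{|M|}{|H^0(K,M)|}\sum_\pi\sum_{A\in\cA}\sum_{h\in H^1(K,M)}w_{Ax(h)}(h).
\]
From now on $N=M$. Let $U=\prod_{p\text{ large}}H^1_{ur}(K_p,M)$. For $u\in U$, formula \eqref{eq:Tate} gives
\[
\gamma_A(h+u)=\gamma_A(h)\prod_{p\in R(h)}[u_p(\phi_p),Ax_p(h)].
\]
Therefore
\[
\Phi_A(h):=\int_U(w\gamma_A)(h+u)\,du=\gamma_A(h)\,w_{Ax(h)}(h).
\]
The factor $\gamma_A(h)$ is $1$ for global $h$, so we can apply \eqref{eq:Poisson} to $\Phi_A$. Its Fourier transform agrees with that of $w\gamma_A$ on $U^\perp$ and vanishes elsewhere. Up to a negligible error, we obtain
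\begin{equation}\label{eq:dual}
\cN(X)=\frac{|M|\,|\Sha^1(K,M^*)|}{|H^0(K,M^*)|}\sum_\pi\sum_{\gamma|_U=1}I_\pi(\gamma),\qquad I_\pi(\gamma)=\int_{H^1(\A_K,M)}w(h)\gamma(h)\,dh,
\end{equation}
where $\gamma$ runs over reciprocity laws.

\subsection{The contribution of one law}

Given $\pi$ and $\gamma$, let $\fq$ be the product of the primes outside $S$ and $\fm$ at which $\gamma_p$ is nontrivial on $H^1_{ur}(K_p,M)$. There are $O(C^{\omega(\fm\fq)})$ pairs $(\pi,\gamma)$ with given $\fm$ and $\fq$. Put $\Lambda=\lambda(\fm)\lambda(\fq)$, and call $p$ \textbf{good} if $p\notin S$ and $p\nmid\fm\fq$. For good $p$ put
\[
r(p)=\int_{\Omega_p}dh,\qquad r_\gamma(p)=\int_{\Omega_p}\gamma_p(h)\,dh,
\]
and let both functions vanish at the other primes. Let $D_\gamma(Y)$ be the sum of $1/|p|$ over the primes with $|p|\le Y$ and $r_\gamma(p)\ne r(p)$. Thus $\gamma\in\cB_\pi$ exactly when $D_\gamma$ is bounded. By Mertens' theorem,
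\begin{equation}\label{eq:Mertens}
D_\gamma(Y)-D_\gamma(y)\le\log\frac{\log2Y}{\log2y}+O(1)\qquad(1\le y\le Y).
\end{equation}

\begin{lemma}\label{lem:mean}
For $Y\ge1$ we have $\Sigma_{r_\gamma}(Y)\ll\Lambda^CY(\log2Y)^{b-1}\exp(-\eta D_\gamma(Y))$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is large. For $\log y\ge1$ and real $t$, Lemma \ref{lem:Cheb}(c) gives
\[
|J_{r_\gamma}(1+1/\log y+it)|\asymp\exp\Big(\operatorname{Re}\sum_{|p|\le y}\frac{r_\gamma(p)}{|p|^{1+it}}\Big)\ll\Lambda^C(\log y)^b\exp(-D(y,t)),
\]
where
\[
D(y,t)=\sum_{\substack{|p|\le y\\p\text{ good}}}\frac1{|p|}\int_{\Omega_p}\big(1-\operatorname{Re}\gamma_p(h)|p|^{-it}\big)\,dh.
\]
We claim that
\begin{equation}\label{eq:distance}
D(y,t)\ge\eta D_\gamma(y)-O(\log\Lambda+\log\log(3+|t|)).
\end{equation}
Define $y_0\le y_1$ by $\log y_0=1/(n|t|)$ and $\log y_1=\max(\log y_0,\Lambda\log^4(3+|t|))$; both are infinite if $t=0$. We compare $D(y,t)$ with $D_\gamma(y)$ in three ranges.

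If $|p|\le y_0$, the argument of $|p|^{-it}$ is at most $1/n$ in absolute value. A value $\gamma_p(h)\ne1$ has argument at least $\pi/n$ in absolute value. So each such prime counted by $D_\gamma(y)$ contributes $\gg1/|p|$ to $D(y,t)$. The primes with $y_0<|p|\le y_1$ are absorbed by the error term in \eqref{eq:distance}. For $|p|>y_1$ we use $\gamma_p^{2n}=1$, which gives
\[
1-\operatorname{Re}\gamma_p(h)|p|^{-it}\ge(2n)^{-2}\big(1-\cos(2nt\log|p|)\big).
\]
If $y>y_1$, then Lemma \ref{lem:Cheb}(c) and partial summation give
\[
\sum_{y_1<|p|\le y}\frac{r(p)}{|p|}\big(1-\cos(2nt\log|p|)\big)=b\int_{\log y_1}^{\log y}\frac{1-\cos 2ntu}u\,du+O(1)=b\log\frac{\log y}{\log y_1}+O(1).
\]
Here the first equality uses $\log y_1\ge\log^4(3+|t|)$, and the second uses $|t|\log y_1\ge1/n$. With \eqref{eq:Mertens}, this proves \eqref{eq:distance}.

We may take $\eta\le b/2$. By \eqref{eq:distance} and \eqref{eq:Mertens}, the integral in \eqref{eq:Halasz} is
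\[
\ll\Lambda^C\exp(-\eta D_\gamma(Y))(\log Y)^\eta\int_{1/\log Y}^1u^{\eta-b-1}\,du\ll\Lambda^C\exp(-\eta D_\gamma(Y))(\log Y)^b.
\]
The last expression is $\gg(\log Y)^{b/2}$, so it also absorbs the term $(\log\log Y)^C$.
\end{proof}

\begin{proposition}\label{prop:onelaw}
Uniformly in $\pi$ and $\gamma$,
\begin{equation}\label{eq:onelaw}
\frac{I_\pi(\gamma)}{X(\log X)^{b-1}}\ll\frac{C^{\omega(\fm\fq)}\Lambda^C}{|\fm|^{1+1/a}|\fq|}\exp(-\eta D_\gamma(X)).
\end{equation}
For fixed $\pi$ and $\gamma$, the left side tends to $c_\pi(\gamma)/\Gamma(b)$ if $\gamma\in\cB_\pi$, and to $0$ otherwise.
\end{proposition}

\begin{proof}
Take the Euler product in the definition of $c_\pi(\gamma)$, delete the terms with $e_p>a$ at large primes, and expand it in terms $d^{-s}$ with $d\ge1$ real. Then $I_\pi(\gamma)$ is the sum of the coefficients with $d<X$. The factors outside $S$ have boundedly many terms, with bounded coefficients, and are of three kinds.
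\begin{itemize}
\item At a good prime the factor is $1+r_\gamma(p)|p|^{-s}$, plus terms $|p|^{-\nu s}$ with $\nu\ge1+1/a$.
\item At $p\mid\fq$ the constant term is the integral of a nontrivial character, so only $\nu\ge1$ occurs.
\item At $p\mid\fm$ the residue of $f_\pi+h$ lies outside $M$, so only $\nu\ge1+1/a$ occurs.
\end{itemize}
Write the product as $J_{r_\gamma}(s)\sum_dk(d)d^{-s}$, and put $d_0=|\fm|^{1+1/a}|\fq|$ and $s_0=1-1/(2a+2)$. Since $s_0(1+1/a)>1$, we find that $k$ is supported on $d\ge d_0$ and
\begin{equation}\label{eq:k}
\sum_d|k(d)|(d/d_0)^{-s_0}\ll C^{\omega(\fm\fq)}.
\end{equation}
Now $I_\pi(\gamma)=\sum_{d<X}k(d)\Sigma_{r_\gamma}(X/d)$. By Lemma \ref{lem:mean}, \eqref{eq:logs} and \eqref{eq:Mertens},
\begin{equation}\label{eq:dominate}
\Sigma_{r_\gamma}(X/d)\ll\Lambda^CX(\log X)^{b-1}\exp(-\eta D_\gamma(X))\frac{(\log2d)^C}d.
\end{equation}
As $\log2d_0\ll\Lambda$, this gives \eqref{eq:onelaw}, and hence the limit when $\gamma\notin\cB_\pi$.

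Suppose $\gamma\in\cB_\pi$, and allow constants to depend on $\pi$ and $\gamma$. By the theory of Artin $L$-functions, $(s-1)^bJ_r(s)$ is holomorphic and nonzero on $\operatorname{Re}s\ge1$. If $c_0$ is its value at $1$, then Delange's Tauberian theorem \cite{Del} gives $\Sigma_r(Y)\sim c_0Y(\log Y)^{b-1}/\Gamma(b)$. Put $r''=r_\gamma-r$. Then $\sum_m|\alpha_{r''}(m)|/m<\infty$ and
\[
\Sigma_{r_\gamma}(Y)=\sum_m\alpha_{r''}(m)\Sigma_r(Y/m).
\]
Dominated convergence applies to the terms with $m\le Y^{1-\epsilon}$. By \eqref{eq:Shiu}, the others contribute
\[
\ll\sum_{l\le Y^\epsilon}\alpha_r(l)\frac Y{l\log Y}\ll\epsilon^bY(\log Y)^{b-1}
\]
for large $Y$. Letting $\epsilon\to0$, we get $\Sigma_{r_\gamma}(Y)\sim c_0J_{r''}(1)Y(\log Y)^{b-1}/\Gamma(b)$.

Finally, once $z>d$, the coefficient $k(d)$ equals the one obtained without deleting any terms. By \eqref{eq:k} and \eqref{eq:dominate} we can pass to the limit term by term in the sum over $d$. The result is $c_\pi(\gamma)/\Gamma(b)$.
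\end{proof}

\subsection{Summing over the laws}

The sum of $1/|\fq|$ diverges, so \eqref{eq:onelaw} is useful only if $D_\gamma(X)$ is usually large. We show that it can be small for only boundedly many laws. This adapts the repulsion principle for characters correlating with a multiplicative function; see \cite{BGS,GHS}.

Fix $\pi$. Call two laws \textbf{close} if their quotient is $\langle\cdot,g\rangle$ for some $g$ that vanishes on $\ker\pi$. By inflation--restriction, each law is close to $O(1)$ others.

\begin{lemma}\label{lem:repulsion}
There are constants $\eta_1,C_1>0$ with the following property. If $\gamma$ and $\gamma'$ have the same polarization and are not close, and $\Lambda'$ is the value of $\Lambda$ for $\gamma'$, then
\[
D_\gamma(X)+D_{\gamma'}(X)\ge\eta_1\log\log X-C_1\log(\Lambda\Lambda').
\]
\end{lemma}

\begin{proof}
Write $\gamma/\gamma'=\langle\cdot,g\rangle$ for a cocycle $g$. Let $\mathcal C$ be the set of $s\in G_K$ for which some minimal pair $(x,\delta)$ has $\delta M=\pi(s)$ and $[x,g(s)]\ne1$.

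This set is nonempty. Indeed, $g(s')\ne0$ for some $s'\in\ker\pi$, so $[x,g(s')]\ne1$ for some minimal pair $(x,\delta)$. If $\pi(s)=\delta M$, then $s$ or $s's$ lies in $\mathcal C$. The set is also stable under conjugation. For $g(usu^{-1})=ug(s)+(1-usu^{-1})g(u)$, and the character $[ux,\cdot]$ kills the second term.

Thus $\mathcal C$ comes from a nonempty union of conjugacy classes in the Galois group of the field cut out by $\pi$ and $g$. This field has bounded degree and is unramified outside $S$ and $\fm\fq\fq'$. Suppose $p$ is good for both laws and $\phi_p\in\mathcal C$. The minimal pair gives an $h\in\Omega_p$ with $\langle h,g\rangle_p\ne1$, by \eqref{eq:Tate}. So $p$ is counted by $D_\gamma$ or by $D_{\gamma'}$. Now apply Lemma \ref{lem:Cheb}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:constant}]
By Lemma \ref{lem:repulsion}, two elements of $\cB_\pi$ with the same polarization are close. So $|\cB_\pi|\ll1$. Likewise, call $\gamma$ \textbf{exceptional} for $\pi$ and $X$ if $D_\gamma(X)+C_1\log\Lambda<\frac12\eta_1\log\log X$. There are $O(1)$ exceptional laws.

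By \eqref{eq:onelaw} and Lemma \ref{lem:Cheb}(b), the other laws contribute $\ll X(\log X)^{b-1-\eta}(\log z)^C$ to \eqref{eq:dual}, which is negligible. By Lemma \ref{lem:Cheb}(a), the right side of \eqref{eq:onelaw} is always $\ll|\fm|^{-1-1/2a}|\fm\fq|^{-1/4a}$. So for any $y\geq1$, the exceptional terms with $|\fm\fq|>y$ contribute $\ll y^{-1/4a}X(\log X)^{b-1}$. The same bound shows that $\sum_\pi\sum_{\gamma\in\cB_\pi}c_\pi(\gamma)$, taken over all bases, converges absolutely. Only finitely many terms have $|\fm\fq|\le y$, and Proposition \ref{prop:onelaw} gives their limits. Letting $X\to\infty$ and then $y\to\infty$, and using \eqref{eq:rescale}, we obtain the formula for $c(\Delta)$.

It remains to study the inner sum for a fixed $\pi$. If at some place no $h$ has $f_\pi+h\in L_v$, then every $c_\pi(\gamma)$ vanishes and there is no adelic solution. Otherwise $c_\pi(1)>0$. Let $\mathbb P_v$ be the probability measure on $H^1(K_v,M)$ proportional to $|v|^{-e_v(f_\pi+h)/a}$, and let $\mathbb P=\prod_v\mathbb P_v$ on the unrestricted product. For $\gamma\in\cB_\pi$ we have $\sum_v\mathbb P_v(\gamma_v\ne1)<\infty$. So $\gamma(h)$ is almost surely a finite product, and $c_\pi(\gamma)=c_\pi(1)\int\gamma\,d\mathbb P$. Since $\gamma\mapsto\gamma(h)$ is a character of $\cB_\pi$,
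\[
\sum_{\gamma\in\cB_\pi}c_\pi(\gamma)=c_\pi(1)\,|\cB_\pi|\;\mathbb P\big(\gamma(h)=1\text{ for all }\gamma\in\cB_\pi\big)\ge0.
\]
If this probability is positive, take a typical point of the event and replace its components outside a large finite set by $0$. This is an adelic solution. Conversely, let $h^0$ be an adelic solution. Choose a finite set $S'$ such that $\gamma_v(h^0_v)=1$ for all $v\notin S'$ and $\gamma\in\cB_\pi$, and such that $\sum_{v\notin S'}\sum_{\gamma\in\cB_\pi}\mathbb P_v(\gamma_v\ne1)<1$. With positive probability, $h$ agrees with $h^0$ on $S'$ and has every $\gamma_v(h_v)=1$ outside $S'$. Such $h$ lie in the event.
\end{proof}

\subsection{Proof of Corollary \ref{cor:nilpotent}}\label{sec:nilpotent}

Put $Z=[\cG,\cG]$ and $V=\cG/Z$, and give $T=V\times Z$ the trivial action. Then $n=|\cG|$, and we take $K=\Q$, $F=\Q(\mu_n)$ and $G=(\Z/n\Z)^\times$. We treat both orderings together; in case (ii), read $\ind(y)=1$ for all $y\ne1$. We will match homomorphisms to $\cG$ with coclasses in $T$, normalizing lifts on inertia as in \cite{KP1}.

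Let $L_v$ consist of the pairs $(f,h)\in H^1(\Q_v,V\times Z)$ for which $f$ lifts to $\cG$. For each prime $p$ and each liftable $f$, choose a lift $s_p(f)$. If $p\nmid n$, a homomorphism $G_{\Q_p}\to\cG$ is a pair $(y,u)$ with $uyu^{-1}=y^p$. For these $p$ we let the chosen pair depend only on $f(\tau_p)$, $f(\phi_p)$ and $p\bmod n$, and we take $y=1$ if $f$ is unramified. For $(f,h)\in L_p$, let $\nu_p(f,h)$ be the exponent of $p$ in the discriminant, or in the product of ramified primes, of $s_p(f)h$. Put $\nu_p=1$ off $L_p$. This ordering is admissible, and $\cL$ and $\inv$ are Frobenian.

Suppose $f:G_\Q\to V$ lifts everywhere locally. A rational number that is everywhere locally an $m$th power is an $m$th power, so $\Sha^1(\Q,Z^*)=0$. By Poitou--Tate duality the obstruction in $H^2(\Q,Z)$ vanishes, and $f$ has a global lift $\tilde f$. At each $p$ it differs from $s_p(f)$ by a homomorphism to $Z$, which is unramified for almost all $p$. As $G_\Q^{\rm ab}=\prod_p\Z_p^\times$ is the product of its inertia groups, we can twist $\tilde f$ so that it agrees with $s_p(f)$ on inertia for every $p$. Both orderings depend only on restrictions to inertia. Hence
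\[
H^1_\cL(\Q,T)\to\Hom(G_\Q,\cG),\qquad(f,h)\mapsto\tilde fh,
\]
is a bijection that preserves the invariant.

Let $\Theta$ be the image of $(\psi,\kappa)$ for some surjection $\psi$. It contains $[\Theta,\Theta]=Z$; put $\bar\Theta=\Theta/Z$. As $Z$ lies in the Frattini subgroup of $\cG$, the map $(\tilde fh,\kappa)$ has image $\Theta$ exactly when the type $\Delta$ of $(f,h)$ has image $\bar\Theta$ in $V\times G$. The largest such type is $\Delta_0=\bar\Theta\times Z$. It is viable: take $f=\psi\bmod Z$, and take $h$ whose inertia groups at primes unramified in $f$ and $F$ generate $Z$. The value $e(x,\delta)$ depends on $\delta$ only through its image in $\bar\Theta$. So every other such $\Delta$ has $a(\Delta)\ge a(\Delta_0)$, and $b(\Delta)\le b(\Delta_0)$ in case of equality.

Let $\delta\in\Delta_0$ and $(u,k)\in\Theta$ have the same image in $\bar\Theta$. Our choice of lifts identifies the $x\in\Delta_0\cap T$ having $e(x,\delta)<\infty$ with the $y\in\Theta\cap\cG$ satisfying $uyu^{-1}=y^k$, and it carries $e$ to $\ind$. Thus $a(\Delta_0)$ is the least index of a nonidentity element of $\Theta\cap\cG$. By Burnside's lemma, $b(\Delta_0)$ is the number of $\Theta$-orbits of elements of $\Theta\cap\cG$ of that index. Theorem \ref{thm:main} now gives (ii).

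For (i), an element $y$ of index $a(\cG)$ has prime order $\ell$, since otherwise a nontrivial power of it would have more cycles. The action of $\Theta$ on $y$ factors through $\cG_\ell\times(\Z/\ell\Z)^\times$, where $\cG_\ell$ is the Sylow $\ell$-subgroup of the nilpotent group $\cG$. The two factors have coprime orders and $\Theta$ surjects onto each, so it surjects onto the product. The orbits are therefore among the classes counted by $b(\Q,\cG)$. So no $\Theta$ exceeds Malle's prediction, and $\Theta=\cG\times G$ attains it if it occurs. It does occur, by Corollary \ref{cor:viable}: the coclass $0$ satisfies $\cL$, and $e(x,1)<\infty$ for every $x\in T$. Since each field comes from the same number of surjections, (i) follows.\qed

\section{Examples}

We begin with the question at the end of \cite{AO}.

\begin{example}
Let $K=\Q$ and $T=C_2$, ordered by discriminant. For each odd $p$ choose either one of the two ramified coclasses $h_p$, and put $L_p=H^1_{ur}(\Q_p,C_2)\cup\{h_p\}$. Require $2$ to be unramified. Choosing $\phi_p$ with $h_p(\phi_p)=0$ shows that $\cL$ is Frobenian, with $a=1$ and $b=1/2$.

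A law with $A\ne0$ has $\gamma_p(h_p)^2=\langle h_p,h_p\rangle_p=-1$ for $p\equiv3\pmod4$. A law $\langle\cdot,g\rangle$ takes the value $(\frac gp)$ on $h_p$ for almost all $p$. So $\cB_\pi$ is trivial, whatever the choice of the $h_p$. Taking $h_p$ to correspond to $\Q_p(\sqrt p)$, we find that the number of squarefree $D\equiv1\pmod4$ with $|D|<X$, such that $D/p$ is a square modulo $p$ for all $p\mid D$, is asymptotic to
\[
\frac1{\sqrt{2\pi}}\prod_{p>2}\Big(1+\frac1{2p}\Big)\Big(1-\frac1p\Big)^{1/2}\cdot\frac X{\sqrt{\log X}}.
\]
\end{example}

\begin{example}\label{ex:obstruction}
Modify the last family by forbidding ramification at $p\equiv3\pmod4$ and setting $L_5=\{\Q_5(\sqrt{10})\}$. A global solution $D$ would be a positive product of primes congruent to $1$ modulo $4$, with $\prod_{p\mid D}(\frac{D/p}p)=-1$. This contradicts quadratic reciprocity. The characters do not detect the obstruction. The only nontrivial one in $\cB_\pi$ is $\langle\cdot,-1\rangle$, and it is trivial on the adelic coclass that equals $10$ at $5$ and is trivial elsewhere.
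\end{example}

\begin{example}\label{ex:thin}
Let $K=\Q$ and $T=C_2^3$, with coordinate subgroups $N_1,N_2,N_3$ of order $2$. Order by the product of ramified primes, and for odd $p$ let
\[
L_p=H^1_{ur}(\Q_p,T)\cup H^1(\Q_p,N_1)\cup H^1(\Q_p,N_2)\cup H^1(\Q_p,N_3).
\]
Then $b(T)=3/4$, while $b(N_1)=b(N_1+N_2)=1$. The surjective coclasses have the predicted order of magnitude $X(\log X)^{-1/4}$, but $|H^1_\cL(\Q,T;X)|\sim cX$.
\end{example}

\begin{example}\label{ex:Heis}
Let $\cG$ be the Heisenberg group over $\mathbb F_q$, with $q$ even, in its regular representation. Then $a=q^3/2$ and $b=3(q-1)$. In the notation of Section \ref{sec:nilpotent}, $V=V_1\oplus V_2$ with $V_i\cong\mathbb F_q$. The involutions are the nonidentity elements above $V_1\cup V_2$, and the centralizer of a noncentral involution is the preimage of the corresponding $V_i$. So $M=T$. Any other type that surjects onto $V$ omits some of the minimal inertia and has a smaller count, so only $T\times G$ contributes to the main term.

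Let $\gamma\in\cB_\pi$ have polarization $A$. Comparing elements of $\Omega_p$ with the same residue shows that $[u,Ax]=1$ for $x,u\in V_i\times Z$. So $A$ comes from a bilinear form $\beta:V_1\times V_2\to\mu_2$. Conversely, the local invariants of $f_1\cup_\beta f_2$, where $f=(f_1,f_2)$, define a law $\gamma_\beta\in\cB_\pi$ with this polarization. No nontrivial character lies in $\cB_\pi$, since the residues of $\Omega_p$ generate $T$ for every odd $p$. Hence $\cB_\pi=\{\gamma_\beta\}$. The number of surjections $G_\Q\to\cG$ of absolute discriminant less than $X$ is therefore asymptotic to
\[
\frac{a^{1-b}}{(b-1)!}\sum_\beta m_\infty(\beta)\prod_p\Big(1-\frac1p\Big)^bm_p(\beta)\cdot X^{1/a}(\log X)^{b-1},\qquad m_v(\beta)=\frac1{|\cG|}\sum_{\psi:G_{\Q_v}\to\cG}\frac{\gamma_{\beta,v}(\psi)}{|\disc\psi|^{1/a}},
\]
where $|\disc\psi|=1$ for $v=\infty$. The summand is unchanged if we modify $\beta$ by one of the $q$ forms that factor through multiplication in $\mathbb F_q$, since their cup products vanish on liftable $f$. For $q=4$, after division by $|\mathrm{Aut}(\cG)|$, this is the constant that Miller and Santens evaluate in \cite[Section 2]{MS} to obtain the asymptotic formula of their Conjecture 1.1.
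\end{example}

\end{document}
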